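\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\go}{g_{\rm out}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Unbounded Topology under Bounded Ricci Curvature]{Unbounded Topology on Noncollapsed Spaces\\ with Bounded Ricci Curvature}
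\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed Riemannian $n$-manifolds with $|\Ric|\le n-1$, bounded diameter and volume bounded from below. We show that for $n\ge 6$ their second Betti numbers are unbounded, even when the Ricci curvature tends to zero. This answers a question of Cheeger and Naber. We also show that infinitely many homeomorphism types occur for $n=5$, so that the Cheeger--Naber finiteness theorem for four-manifolds holds in no higher dimension. Finally, we show that the Gromov--Hausdorff limits of such manifolds need not be locally contractible, and hence need not be homeomorphic to real analytic varieties, and that their singular set can be an arbitrary closed subset of an $(n-6)$-torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the topology of closed connected Riemannian manifolds which satisfy
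\begin{equation}\label{e:class}
|\Ric_{M^n}|\le n-1\, ,\qquad \Vol(M)\ge {\rm v}>0\, ,\qquad \diam(M)\le {\rm d}\, ,
\end{equation}
and about the topology of their Gromov--Hausdorff limits $M^n_j\to X$.

In dimension four both are under control. Building on \cite{A89,BKN}, Cheeger and Naber \cite{CN} proved that \eqref{e:class} allows only finitely many diffeomorphism types, and that every limit is an orbifold. Much of the analysis extends to all dimensions. The singular set of $X$ has codimension four \cite{CN}. Jiang and Naber \cite{JN} proved that it is rectifiable with finite $(n-4)$-measure, and that the curvature of $M$ is bounded in $L^2$. The lower strata are rectifiable by \cite{CJN}.

It has been unclear how much topology these estimates control. The fundamental group has only finitely many possibilities \cite{A90}. If the upper Ricci bound is dropped, little else survives: Perelman \cite{Pe} found examples with unbounded $b_2$, Menguy \cite{Me} found examples of infinite topological type, and Li and Naber \cite{LN} found Cantor singular sets. These constructions rely on large positive curvature at small scales. Under \eqref{e:class} every blow-up is Ricci flat, and the known results point toward tame behavior. For instance, limits of polarized K\"ahler--Einstein manifolds are projective varieties \cite{DS}, and Huang and Ozuch \cite{HO} have proved a partial orbifold regularity theorem for limits of Einstein five-manifolds.

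We address three problems. In the last section of \cite{CN}, after pointing to Calabi--Yau examples of Hein and Naber with unbounded $b_3$ in dimensions $n\ge6$, Cheeger and Naber ask whether \eqref{e:class} bounds $b_2$. Next, those examples leave open whether the finiteness theorem extends to dimension five. Finally, there is the expectation, going back to \cite[Conjecture 6.4]{Na}, that noncollapsed limits are homeomorphic to real analytic varieties. We show that in the class \eqref{e:class} all three have negative answers.

\subsection{Main Results on Manifolds}

Our first result answers the question of Cheeger and Naber.

\begin{theorem}[Unbounded Second Betti Number]\label{t:b2}
For each $n\ge 6$ there are a compact flat orbifold $X^n$, a constant ${\rm v}>0$ and closed Riemannian manifolds $M^n_j\to X$ such that
\[
|\Ric_{M_j}|\le j^{-1}\, ,\qquad \Vol(M_j)\ge{\rm v}\, ,\qquad b_2(M_j)\ge j\, .
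\]
\end{theorem}

In dimension five, finiteness fails within a single homotopy type.

\begin{theorem}[Failure of Finiteness in Dimension Five]\label{t:five}
There are pairwise nonhomeomorphic closed Riemannian manifolds $(M^5_j,g_j)$, all homotopy equivalent to the lens space $S^5/\dZ_3$, which satisfy
\[
|\Ric_{g_j}-4g_j|\le j^{-1}
\]
and converge without collapsing to a round orbifold $S^5/\dZ_9$.
\end{theorem}

Together with \cite{CN}, this shows that the class \eqref{e:class} contains finitely many diffeomorphism types for all ${\rm v}$ and ${\rm d}$ if and only if $n\le4$.

\subsection{Main Results on Limit Spaces}

Infinitely much topology can also persist in a limit.

\begin{theorem}[Infinite Topological Type]\label{t:infinite}
There is a limit $X$ of eight-manifolds satisfying \eqref{e:class}, with exactly one singular point $x$, such that for every neighborhood $U$ of $x$ the image of $H_4(U;\dZ_2)\to H_4(X;\dZ_2)$ is infinite dimensional.
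\end{theorem}

Thus $X$ is not locally contractible and cannot be triangulated. By \cite{Lo} it is not homeomorphic to a real analytic variety. Products with flat tori give the same conclusion for every $n\ge8$. Our last result shows that in codimension six the rectifiability theorem of \cite{CJN} cannot be improved to a stratification by manifolds.

\begin{theorem}[Arbitrary Singular Sets]\label{t:cantor}
Let $n\ge7$ and let $K$ be a nonempty closed subset of a flat torus $T^{n-6}$. There is a limit $X$ of $n$-manifolds satisfying \eqref{e:class} whose singular set is bi-Lipschitz to $K$.
\end{theorem}

For example, the singular set can have any Hausdorff dimension in $[0,n-6]$, or be a Cantor set of positive $(n-6)$-measure.

\begin{remark}
Our metrics are not exactly Einstein, and we prove nothing about the Einstein versions of these problems. In particular the results do not contradict the codimension five orbifold conjecture discussed in \cite{HO}. We also leave open whether $b_2$ is bounded when $n=5$.
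\end{remark}

\subsection{Outline of the Proofs}

We start from a space which is singular along a flat torus $T$, with transverse cone a Calabi--Yau hypersurface $\{P(z)=0\}$ or its quotient by $\dZ_3$. We replace a neighborhood of $T$ by
\[
\{(y,z):\ y\in T,\ P(z)=f(y)\}\, ,
\]
where $f:T\to\dC$ is small. The topology is governed by $f$. For an Einstein metric $f$ would have to solve, to leading order, an elliptic equation, and this limits its oscillation. The main point of the paper is that a two-sided Ricci bound imposes much less.

\subsubsection{Regular fibers}
If we put the Ricci flat metric on each fiber, the Ricci tensor of the total space has a leading term which is quadratic in $\nabla\log f$ and linear in $\nabla^2\log f$. We remove it by solving the linearized Einstein equation on the fibers. For the six dimensional quadric cone there is no obstruction. The remaining error is a positive power of $|f|$, so $f$ may vanish to high order on any closed set. This gives Theorem \ref{t:cantor}.

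For the four dimensional cone $\dC^2/\dZ_9$ there are obstructions. One is avoided by asking that $\arg f$ be almost harmonic, with gradient almost orthogonal to that of $|f|$. The other we cancel by adding Weyl curvature along $T$. That curvature is large, but it is bounded independently of the size of the fibers, so a logarithmic cutoff removes it at a vanishing cost in Ricci curvature. Taking $f=te^{ijy}$ on a circle gives Theorem \ref{t:five}.

\subsubsection{Zeros of $f$}
At a zero of $f$ we insert a complete Calabi--Yau metric on $\dC^3$ or $\dC^4$. Letting zeros accumulate gives Theorem \ref{t:infinite}. For the cone $\dC^2/\dZ_9$, each zero creates an orbifold point $\dC^3/\frac13(1,-1,1)$. This point has no crepant resolution. However, it is isometric to $\dC^3/\frac13(1,1,1)$, which is resolved by Calabi's Ricci flat metric. Each zero therefore contributes a class in $H^2$, and this gives Theorem \ref{t:b2}.

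\subsubsection{Related constructions}
Families of Ricci flat fibers were glued into special holonomy metrics in \cite{JK,Li2}. The relation between the obstruction and the curvature of the orbifold is due to Biquard \cite{Bi}, and our use of the tensor $\nabla^2\phi-2g$ follows \cite{BH}. Desingularizations of four-orbifolds with bounded Ricci curvature appear in \cite{Oz}. Calabi--Yau metrics on $\dC^n$ of the type we need were discovered in \cite{Li,CR,Sz}; we reprove their existence because we need a specific decay rate. Theorem \ref{t:cantor} is an analogue of Simon's theorem on stable minimal hypersurfaces \cite{Si}. The use of Brieskorn manifolds to produce fake lens spaces goes back to Petrie \cite{Pet}.

\section{Background and Preliminaries}

\subsection{Conventions}

On a complex manifold we write $\omega[u]=\frac i2\partial\bar\partial u$ and $g[u]=\omega[u](\cdot,J\cdot)$, so that $g[|z|^2]$ is the Euclidean metric. We put $d^cu=-du\circ J$. A product of one-forms means the symmetric product. Let $\zeta_q=e^{2\pi i/q}$, and let $\frac1q(a_1,\dots,a_m)$ be the group generated by the diagonal matrix with entries $\zeta_q^{a_i}$.

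At a Ricci flat metric the linearization of the Ricci tensor is
\begin{equation}\label{e:lin}
\Ric'(h)=\tfrac12Lh+\sym\nabla\beta(h)\, ,\qquad Lh=\nabla^*\nabla h-2\mathring Rh\, ,\qquad \beta(h)={\rm div}\,h-\tfrac12d\,\tr\, h\, ,
\end{equation}
and we have $\beta\circ\Ric'=0$ and $\beta\circ L=\nabla^*\nabla\circ\beta$.

Our spaces carry a radius function $r$. A metric has \emph{bounded geometry at scale $r$} if, after dividing it by $r(x)^2$, there is a chart of definite size about each point $x$ in which the metric, its inverse and their derivatives are bounded. Estimates written $O(\cdot)$ include derivatives at this scale. Thus $h=O(r^a)$ means $|\nabla^jh|\le C_jr^{a-j}$. We also use the pointwise norm
\[
\|h\|=r^{-1}|h|+|\nabla h|+r|\nabla^2h|\, .
\]

Fix a smooth $\chi:\dR\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For small $s$, the logarithmic cutoff $\chi_s(x)=\chi(\log|x|/\log s)$ equals $1$ for $|x|\ge s$, vanishes for $|x|\le s^2$, and satisfies
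\begin{equation}\label{e:log}
|x|^j|\nabla^j\chi_s|\le C_j|\log s|^{-1}\qquad (j\ge1)\, .
\end{equation}

\subsection{The Two Model Cones}

We treat two polynomials $P$ on $\dC^{m+1}$ in parallel. Each is homogeneous of degree $D$ for weights $(a_i)$, and is invariant under a finite group $\Gamma$:
\[
\begin{array}{llllll}
{\rm (Q)}& m=3,& P=z_1^2+\dots+z_4^2,& (a_i)=(\frac32,\frac32,\frac32,\frac32),& D=3,&\Gamma=\{1\};\\[3pt]
{\rm (A)}& m=2,& P=z_1z_2-z_3^3,& (a_i)=(3,3,2),& D=6,&\Gamma=\frac13(1,-1,1).
\end{array}
\]
For $\ell\in\dC$ let $\delta_\ell(z)=(e^{a_i\ell}z_i)$, so that $P\circ\delta_\ell=e^{D\ell}P$. Let $\kappa$ be complex conjugation.

In case (Q) put $r=|z|^{2/3}$. In case (A) let $r^2$ be the positive root $s$ of $s^3-3|z_3|^2s=|z_1|^2+|z_2|^2$, which is unique and simple. Then $r$ is smooth away from $0$, is invariant under $\Gamma$ and $\kappa$, and satisfies $r\circ\delta_\ell=e^{{\rm Re}\,\ell}r$. On $\cC=P^{-1}(0)$ the metric $g_\cC=g[r^2]$ is a Ricci flat cone. In case (Q) it is the conifold metric, which is not flat. In case (A) the map $(u,v)\mapsto(u^3,v^3,uv)$ gives $r^2=|u|^2+|v|^2$ and isometries
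\[
\cC=\dC^2/\tfrac13(1,-1)\, ,\qquad \cC/\Gamma=\dC^2/\tfrac19(1,2)\, .
\]

Choose an equivariant tubular neighborhood of $\cC\cap\{r=1\}$ in $\{r=1\}$ and extend it homogeneously. This gives a retraction
\[
p:\{|P|<c_0r^D\}\to\cC\setminus\{0\}
\]
which preserves $r$, commutes with $\delta_\ell$, $\Gamma$ and $\kappa$, and makes $(P,p)$ a diffeomorphism onto its image. We also fix a $\Gamma$-invariant Riemannian metric $\hat g$ on $\dC^{m+1}\setminus\{0\}$ with $\delta_\ell^*\hat g=e^{2{\rm Re}\,\ell}\hat g$.

Define $\Omega_t$ on $P^{-1}(t)$ by $dP\wedge\Omega_t=dz_1\wedge\dots\wedge dz_{m+1}$. Let $\nu_t$ be the constant multiple of $\Omega_t\wedge\bar\Omega_t$ normalized by $\nu_0=\omega[r^2]^m$. Near $\cC\setminus\{0\}$ write $\omega[r^2]^m=e^{\cF}\nu_t$ on $P^{-1}(t)$. The function $\cF$ is smooth, is invariant under $\delta_\ell$, and vanishes on $\cC$. Hence
\begin{equation}\label{e:F}
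|\cF|\le C|P|r^{-6}\ \text{ in case (A)}\, ,\qquad \cF=\log\big(1+\tfrac12|P|^2r^{-6}\big)\ \text{ in case (Q)}\, .
\end{equation}
For the second formula, note that a potential $\varphi(s)$ with $s=|z|^2$ has fiberwise volume density proportional to $s\varphi'^3+(s^2-|P|^2)\varphi'^2\varphi''$, and take $\varphi=s^{2/3}$.

\subsection{The Ricci Flat Smoothings}

Let $N=P^{-1}(1)$. We will twice use the following remark. On an affine manifold, a proper positive function $\Psi$ which is strictly plurisubharmonic near infinity can be changed on a compact set so as to be strictly plurisubharmonic everywhere. Indeed, for large $a$ and small $\epsilon$, join $a+\epsilon|z|^2$ to $\Psi$ by a regularized maximum on $\{a-1\le\Psi\le a+1\}$.

Applied to $r^2$, this gives an asymptotically conical K\"ahler metric on $N$, whose Ricci potential is $O(r^{-6})$ by \eqref{e:F}. By \cite[Theorem 2.1]{CH}, the Monge--Amp\`ere equation with Ricci potential $O(r^a)$ has a solution which is $O(r^{a+2})$ if $-2m<a<-2$, and which is $br^{2-2m}+O(r^{a+2})$ if $a$ is slightly less than $-2m$. We obtain a strictly plurisubharmonic $\phi$ on $N$ with
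\begin{equation}\label{e:phi}
\omega[\phi]^m=\nu_1\, ,\qquad \phi=r^2+O(r^{-2})\, ,\qquad \phi=r^2+br^{-2}+O(r^{-2-\epsilon})\ \text{ in case (A)}\, .
\end{equation}
By the maximum principle $\phi$ is unique, so it is invariant under $\Gamma$, $\kappa$ and $\delta_{2\pi i/D}$. The Ricci flat metric $g_N=g[\phi]$ is Stenzel's metric on $T^*S^3$ in case (Q), and is a hyperk\"ahler ALE metric with $b_2(N)=2$ in case (A).

We identify the ends of $N$ and $\cC$ by $p$. The complex structures then differ by $O(r^{-D})$. Therefore $g_N-g_\cC$ is $O(r^{-3})$ in case (Q) and $O(r^{-4})$ in case (A).

Since $\Delta\phi=4m$ and $g_N$ is Ricci flat and K\"ahler, the forms $d\phi$ and $d^c\phi$ are annihilated by $\nabla^*\nabla$. It follows from \eqref{e:lin} that
\begin{equation}\label{e:o}
o=\nabla^2\phi-2g_N\, ,\qquad o'=\sym\nabla d^c\phi
\end{equation}
are trace free, divergence free and in the kernel of $L$. Both are $O(r^{-3})$.

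Finally, we extend $\phi$ to a function $\Phi$ on $\{P\neq0\}$ by $\Phi(\delta_\ell\xi)=e^{2{\rm Re}\,\ell}\phi(\xi)$ for $\xi\in N$.

\subsection{Isolated Orbifold Points}

\begin{lemma}\label{l:isolated}
Let $(Z,g)$ be a compact Riemannian orbifold with $|\Ric|<\epsilon$, and let $x$ be an isolated singular point with tangent cone $\dR^n/G$. Each of the following changes can be made in an arbitrarily small neighborhood of $x$, keeping $|\Ric|<\epsilon$ and moving $Z$ arbitrarily little in Gromov--Hausdorff distance.
\begin{enumerate}
\item Make the metric flat near $x$.
\item Replace a neighborhood of $x$ by a large compact part of a Ricci flat ALE orbifold asymptotic to $\dR^n/G$, suitably rescaled.
\end{enumerate}
\end{lemma}

\begin{proof}
In normal coordinates $g=g_{\dR^n}+q$ with $q=O(|x|^2)$. By \eqref{e:log},
\[
\Ric(g_{\dR^n}+\chi_sq)=\chi_s\Ric(g)+O(|\log s|^{-1})\, ,
\]
which proves (1). For (2), apply (1) and fix an annulus in the flat region. As the ALE metric is scaled down it converges smoothly to the flat metric on this annulus, and we interpolate there.
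\end{proof}

\section{The Gluing Theorem}

In this section we state the construction behind all four theorems. It is proved in Sections \ref{s:linear}--\ref{s:glue}.

For a function $f$ on a flat $k$-manifold with metric $dy^2$, put
\[
Z_f=\{(y,z):P(z)=f(y)\}\, ,\qquad \bar g=dy^2+g[\Phi]\, ,\qquad \go=dy^2+p^*g_\cC\, .
\]
Both tensors are restricted to $Z_f$. The first is defined where $f\ne0$. The second is defined where $|f|<c_0r^D$, and it is Ricci flat.

Let $T$ be a flat $k$-torus. Let $Y$ be a compact connected space which is a smooth Riemannian manifold except at one point, near which it is isometric to $\{r<r_0\}\subset\cC/\Gamma$. We take $r_0$ smaller than the injectivity radius of $T$. For small $f:T\to\dC$, let $M_f$ be obtained from $T\times Y$ by removing $T\times\{r\le r_0/2\}$ and attaching the \emph{tube} $(Z_f\cap\{r<r_0\})/\Gamma$ by the map $(y,z)\mapsto(y,p(z))$.

\begin{definition}\label{d:adm}
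An \emph{$A$-admissible covering} for $f$ is a finite collection of balls $B_\alpha=B_{s_\alpha}(y_\alpha)\subset T$ with $s_\alpha\le r_0/4$, together with numbers $\rho_\alpha>0$, such that the following hold.
\begin{enumerate}
\item[(a1)] The balls $B_{s_\alpha/2}(y_\alpha)$ cover $T$, and each $B_\alpha$ meets at most $A$ others. If $B_\alpha$ meets $B_{\alpha'}$, then $s_\alpha\le As_{\alpha'}$ and $\rho_\alpha\le A\rho_{\alpha'}$.
\item[(a2)] On the unit ball, the function $\eta\mapsto(\rho_\alpha s_\alpha)^{-D}f(y_\alpha+s_\alpha\eta)$ is either $e^{D\ell}$ with $|\ell|_{C^{10}}\le A$, or else $k=2$ and it is a real linear isometry $\dR^2\to\dC$. We call $B_\alpha$ \emph{regular} or \emph{critical} accordingly.
\item[(a3)] The critical balls are pairwise disjoint.
\end{enumerate}
\end{definition}

Near a zero of such an $f$, the function $z$ is a coordinate system on $Z_f$. Thus $M_f$ is a manifold in case (Q). In case (A) it is an orbifold with one singular point $\dC^3/\Gamma$ for each zero of $f$. Where $f\neq0$ we write $f=e^{D(\sigma+i\vartheta)}$ and define
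\[
\cD(f)=\sup_{\{f\ne0\}}\Big(|\Delta\vartheta|+|\langle\nabla\sigma,\nabla\vartheta\rangle|\Big)\, .
\]
This is unchanged when $f$ is multiplied by a constant.

\begin{theorem}[Gluing]\label{t:glue}
There is a constant $C_0=C_0(k)$, and for each $A$ there are $\rho_0,C>0$, with the following property. If $f$ has an $A$-admissible covering with all $\rho_\alpha\le\rho_0$, then $M_f$ carries a metric $g_f$ such that:
\begin{enumerate}
\item Outside the tube $g_f$ is the product metric. Over $B_\alpha$ it equals $\go$ where $r\ge2As_\alpha$.
\item On the part of the tube over $B_\alpha$,
\[
|\Ric|\le Cs_\alpha^{-2}\rho_\alpha^{1/2}\ \text{ in case {\rm(Q)}}\, ,\qquad
|\Ric|\le Cs_\alpha^{-2}|\log\rho_\alpha|^{-1}+C_0\cD(f)\ \text{ in case {\rm(A)}}\, .
\]
\item The projection $M_f\to T$ is $2$-Lipschitz. If $s\le r_0/2$, and $C\rho_\alpha s_\alpha\le s$ whenever $B_\alpha$ meets $B_s(y_0)$, then $Q_s(y_0)=\{|y-y_0|<s,\ r\le s\}$ has diameter at most $Cs$.
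\item As $t\to0$, the spaces $(M_{tf},g_{tf})$ converge to $T\times Y$ in the Gromov--Hausdorff sense.
\end{enumerate}
\end{theorem}

In (4) we use the same balls for $tf$, with the numbers $t^{1/D}\rho_\alpha$. It is essential that $C_0$ does not depend on $A$.

\section{The Linearized Equation on the Fibers}\label{s:linear}

Let $\cS_a$ be the space of symmetric two-tensors on $\dR^k\times N$ which are invariant under $\Gamma$ and under translations of $\dR^k$, and which are $O(r^a)$. The \emph{$N$-block} of such a tensor is its restriction to $TN$. In this section $\Ric'$ is taken at $dy^2+g_N$.

\begin{proposition}\label{p:linear}
Let $E\in\cS_{-3}$ satisfy $\beta(E)=0$. In case {\rm(Q)} there is $h\in\cS_0$ with $\Ric'(h)=E$. In case {\rm(A)}, if the $N$-block of $E$ is $\kappa$-invariant, there is $h\in\cS_2$ with $\Ric'(h)=E$.
\end{proposition}

We use the Fredholm theory of \cite{LM}, in weighted H\"older spaces. For $\gamma$ outside a discrete set, $L$ is Fredholm from tensors of order $r^{-\gamma}$ on $N$ to tensors of order $r^{-2-\gamma}$. Its image is the $L^2$-annihilator of the space $\cK$ of solutions of $Lh=0$ which are $O(r^{2-2m+\gamma})$. Fix such a $\gamma\in(0,1)$.

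The operator $L$ preserves the splitting into blocks. On the blocks involving $\dR^k$, and on the trace, it is the rough Laplacian. The maximum principle therefore shows that $\cK$ consists of trace free tensors on $N$.

\subsection{The Cokernel}

\begin{lemma}\label{l:kernel}
In case {\rm(Q)} we have $\cK=0$. In case {\rm(A)}, the elements of $\cK$ which are invariant under $\Gamma$ and $\kappa$ are the multiples of $o$.
\end{lemma}

\begin{proof}
We use two standard facts. Parallel bundle maps intertwine $L$ and the Hodge Laplacian \cite{SW}. On an asymptotically conical $2m$-manifold, the $L^2$ harmonic $q$-forms are naturally isomorphic to $H^q_c$ if $q<m$, and to the image of $H^m_c\to H^m$ if $q=m$ \cite[Theorem 1A]{HHM}.

In case (Q) the elements of $\cK$ are $O(r^{-4+\gamma})$, hence in $L^2$. Letting a symmetric endomorphism act on the pair $(\omega[\phi],{\rm Re}\,\Omega_1)$ gives a parallel map to $\Lambda^2\oplus\Lambda^3$. It is injective, since the stabilizer of the pair is $SU(3)$. For $N=T^*S^3$ we have $H^2_c=0$, and $H^3_c\to H^3$ vanishes because the zero section has self-intersection zero. Hence $\cK=0$.

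In case (A) the trace free symmetric tensors are $\Lambda^-\otimes\Lambda^+$, and $\Lambda^+$ is trivialized by parallel forms. So $\cK\subset\mathcal H\otimes\dR^3$, where $\mathcal H$ is the space of decaying anti-self-dual forms with $\Delta\alpha=0$. For such a form $*d\alpha$ is a decaying harmonic one-form, and so it vanishes. Expanding at infinity gives $\alpha=r^{-2}\alpha_\infty+O(r^{-2-\epsilon})$ with $\alpha_\infty$ constant, and $d\alpha=0$ forces $\alpha_\infty=0$. Thus $\alpha\in L^2$, and $\mathcal H$ injects equivariantly into $H^2(N;\dR)=\dR^2$.

The group generated by $\Gamma$ and $\kappa$ is the symmetric group $S_3$, and it preserves the orientation. Since $\Gamma$ acts freely on $N$, the Lefschetz formula shows that its generator has trace $-1$ on $H^2$. Hence $H^2$ is the two dimensional irreducible representation $V$. The generator fixes the K\"ahler form and multiplies $\Omega_1$ by $\zeta_3$, so $\dR^3$ is the sum of $V$ and a line. The invariant part of $V\otimes\dR^3$ is therefore one dimensional. It contains $o$, and $o\neq0$ because $\nabla^2\phi=2g_N$ would make $N$ Euclidean.
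\end{proof}

\subsection{Cancelling the Obstruction by Weyl Curvature}

In case (A), let $\alpha_0=r\,dr$ and $\alpha_1=r\,d^cr$ on $\dC^2$, and put
\[
H=\alpha_0^2+3\alpha_1^2-r^2g_\cC\, .
\]
The three tensors $\alpha_0^2$, $\alpha_1^2$, $r^2g_\cC$ have traces $r^2$, $r^2$, $4r^2$, divergences $5\alpha_0$, $-\alpha_0$, $2\alpha_0$, and Laplacians $2g_\cC$, $2g_\cC$, $8g_\cC$. So $H$ is trace free, divergence free and harmonic, and it solves the linearized Einstein equation on $\cC$. Let $\tilde H$ be a tensor on $N$, invariant under $\Gamma$ and $\kappa$, which equals $H$ near infinity. Then $\Ric'(\tilde H)=O(r^{-4})$ and $\beta(\tilde H)=O(r^{-3})$.

\begin{lemma}\label{l:pairing}
$\int_N\langle\Ric'(\tilde H),o\rangle\ne0$.
\end{lemma}

\begin{proof}
By \eqref{e:phi} we have $g_N=g_\cC+b\,g[r^{-2}]+O(r^{-4-\epsilon})$, where
\[
g[r^{-2}]=r^{-6}(2\alpha_0^2+2\alpha_1^2-r^2g_\cC)\, .
\]
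It follows that $\nabla\phi=(2r-4br^{-3})\partial_r+O(r^{-3-\epsilon})$, and so
\[
o=\tfrac12\mathcal L_{\nabla\phi}g_N-2g_N=8br^{-6}(\alpha_0^2-\alpha_1^2)+O(r^{-4-\epsilon})\, .
\]
Let $v_0=\Vol(S^3/\dZ_3)$. Since $o$ is trace free and divergence free,
\[
0<\int_N|o|^2=\int_N\langle o,\nabla^2\phi\rangle=\lim_{R\to\infty}\int_{r=R}o(\nabla\phi,\partial_r)=16\,b\,v_0\, .
\]
Thus $b>0$. The term $\sym\nabla\beta(\tilde H)$ in \eqref{e:lin} pairs to zero with $o$ after an integration by parts. Finally $\langle H,o\rangle=-16br^{-2}+O(r^{-2-\epsilon})$, and Green's formula gives
\[
\int_N\langle L\tilde H,o\rangle=\lim_{R\to\infty}\int_{r=R}\Big(\langle H,\nabla_{\partial_r}o\rangle-\langle\nabla_{\partial_r}H,o\rangle\Big)=96\,b\,v_0\, .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:linear}]
In case (Q) put $E'=E$. In case (A) use Lemma \ref{l:pairing} to choose $c$ such that $E'=E-c\,\Ric'(\tilde H)$ is orthogonal to $o$. Its $N$-block is invariant under $S_3$. In both cases Lemma \ref{l:kernel} shows that $E'$ is orthogonal to $\cK$. So $\frac12Lh'=E'$ has a solution $h'=O(r^{-\gamma})$, which we average over $\Gamma$.

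Now $\nabla^*\nabla\beta(h')=2\beta(E')=0$ and $\beta(h')$ decays, so $\beta(h')=0$. Hence $\Ric'(h')=E'$. We take $h=h'$ in case (Q) and $h=h'+c\tilde H$ in case (A).
\end{proof}

\section{The Model over a Regular Ball}\label{s:regular}

In this section $f=\rho^De^{D\ell}$ on the unit ball of $\dR^k$, where $\ell=\sigma+i\vartheta$ and $|\ell|_{C^{10}}\le A$. Constants $C$ depend on $A$, and $\rho$ is small.

\begin{proposition}\label{p:regular}
There is a $\Gamma$-invariant metric $g$ on $Z_f\cap\{r\le2\}$, with bounded geometry at scale $r$ and uniformly equivalent to $dy^2+\hat g$, such that:
\begin{enumerate}
\item $\|g-\bar g\|\le C\rho^{1/2}$ and $g\ge(1-C\rho^{1/2})dy^2$.
\item For each $\epsilon>0$ we have $\|g-\go\|\le C_\epsilon\rho^{1/2}$ on $\{r\ge\epsilon\}$, once $\rho\le\rho(\epsilon,A)$.
\item $|\Ric|\le C\rho^{1/2}$ in case {\rm(Q)}, and $|\Ric|\le C|\log\rho|^{-1}+C_0\cD(f)$ in case {\rm(A)}.
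\end{enumerate}
\end{proposition}

\subsection{The Ricci Curvature of $\bar g$}

We parametrize $Z_f$ by pairs $(y,\xi)$ with $\xi\in N$, through $z=\delta_{\log\rho+\ell(y)}\xi$. Write $r_N=r(\xi)$, so that $r=\rho e^\sigma r_N$. Differentiating $\Phi=\rho^2e^{2\sigma}\phi$ gives
\begin{equation}\label{e:gbar}
\bar g=dy^2+\rho^2e^{2\sigma}\Big(g_N+d\sigma\,d\phi+d\vartheta\,d^c\phi+\phi\,(d\sigma^2+d\vartheta^2)\Big)\, .
\end{equation}
Since $p$ commutes with $\delta_\ell$, the metric $\go$ is given by the same formula with the metric, potential and complex structure of $N$ replaced by those of $\cC$. Hence
\begin{equation}\label{e:two}
\bar g=dy^2+\rho^2e^{2\sigma}g_N+O(r)\, ,\qquad\text{and}\qquad \bar g=\go+O(r_N^{-3})\ \text{ for large }r_N\, .
\end{equation}
Use the first estimate where $r_N\le\rho^{-1/2}$ and the second elsewhere. We see that $\bar g$ has bounded geometry at scale $r$, is uniformly equivalent to $dy^2+\hat g$, and is at least $(1-C\rho^{1/2})dy^2$.

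We identify a tensor on $Z_f$ with a family, depending on $y$, of translation invariant tensors on $\dR^k\times N$. We do this by matching components in orthonormal frames of $dy^2+\rho^2e^{2\sigma}g_N$ and of $dy^2+g_N$.

\begin{lemma}\label{l:expansion}
Where $r_N\le\rho^{-1/2}$ we have $\Ric(\bar g)=E(y)+O(r)$, with
\[
E=E_1[\nabla^2\sigma]+E_2[d\sigma\otimes d\sigma]+E_3[d\vartheta\otimes d\vartheta]+E_4[\nabla^2\vartheta]+E_5[d\sigma\otimes d\vartheta]\, .
\]
The $E_i$ are fixed $O(k)$-equivariant linear maps with values in $\cS_{-3}\cap\ker\beta$. The values of $E_1,E_2,E_3$ are $\kappa$-invariant.
\end{lemma}

\begin{proof}
Fix $(y_0,\xi_0)$ and let $s$ be the value of $r$ there. With $y=y_0+s\eta$, the metric $s^{-2}\bar g$ is
\[
d\eta^2+e^{2\sigma'}\Big(g'+d\sigma'\,d\phi'+d\vartheta'\,d^c\phi'+\phi'\,(d\sigma'^2+d\vartheta'^2)\Big)\, ,
\]
where $(g',\phi')=r(\xi_0)^{-2}(g_N,\phi)$ and $\sigma'+i\vartheta'=\ell(y_0+s\eta)-\ell(y_0)$. The pair $(g',\phi')$ is bounded with all derivatives in a chart of definite size about $\xi_0$. Regard $s$ as a free parameter in $\sigma'$ and $\vartheta'$. At $s=0$ the metric is a Ricci flat product, and we expand the Ricci tensor at $\eta=0$ in powers of $s$, with a uniform remainder $O(s^3)$.

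The first order term vanishes. To see this we may undo the constant rescaling. The first variation of the metric is then
\[
2\sigma_1g_N+d\sigma_1\,d\phi+d\vartheta_1\,d^c\phi=\sym\nabla(\sigma_1\,d\phi+\vartheta_1\,d^c\phi)-\sigma_1o-\vartheta_1o'\, ,
\]
where $\sigma_1,\vartheta_1$ are linear functions on $\dR^k$. The first term on the right is a Lie derivative. By \eqref{e:o} the other two are trace free, divergence free and in the kernel of $L$. All three are annihilated by $\Ric'$.

The second order term is linear in $\nabla^2\ell(y_0)$ and quadratic in $d\ell(y_0)$. Scaling back gives the expansion, with $O(k)$-equivariant coefficients. The same computation for the cone gives zero, since $\go$ is Ricci flat. The data of $N$ and $\cC$ differ by a relative error $O(r_N^{-3})$, so the coefficients lie in $\cS_{-3}$. Formula \eqref{e:gbar} is invariant under $(\xi,\vartheta)\mapsto(\kappa\xi,-\vartheta)$, which gives the statement about $\kappa$.

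Finally put $\lambda=\rho e^{\sigma(y_0)}$ and let $\rho\to0$. Near $y_0$ the metrics $\lambda^{-2}\bar g$ converge to $\dR^k\times N$, and their Ricci tensors divided by $\lambda^2$ converge in $C^1_{\rm loc}$ to $E(y_0)$. The contracted Bianchi identity gives $\beta(E(y_0))=0$. The two-jet of $\ell$ is arbitrary, so each $E_i$ takes values in $\ker\beta$.
\end{proof}

\subsection{Proof of Proposition \ref{p:regular}}

In case (Q) put $E^-=0$. In case (A) put
\[
E^-=k^{-1}\Delta\vartheta\,E_4[{\rm Id}]+k^{-1}\langle\nabla\sigma,\nabla\vartheta\rangle\,E_5[{\rm Id}]\, ,
\]
so that $|E^-|\le C_0\cD(f)$. By equivariance, the $N$-block of $E_i[\,\cdot\,]$ depends only on the trace of the argument. So in case (A) the $N$-block of $E-E^-$ is $\kappa$-invariant.

In both cases $E(y)-E^-(y)$ ranges in a fixed finite dimensional space of tensors to which Proposition \ref{p:linear} applies. Choose a linear solution operator on that space. We obtain $h(y)$, with bounded derivatives in $y$, such that $\Ric'(h(y))=E^-(y)-E(y)$. Define
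\[
g=\bar g+\rho^2e^{2\sigma}\psi\, h\, ,\qquad \psi=\chi\Big(\frac{4\log r_N}{|\log\rho|}\Big)\, .
\]
The correction is $O(r^2)$ and is supported where $r_N\le\rho^{-1/2}$, that is, where $r\le C\rho^{1/2}$. Together with \eqref{e:two} this proves everything except (3).

Where $r_N\ge\rho^{-1/2}$ we have $g=\bar g$, and \eqref{e:two} gives $|\Ric|\le Cr^{-2}r_N^{-3}\le C\rho^{1/2}$.

Where $r_N\le\rho^{-1/2}$, rescale as in Lemma \ref{l:expansion}. The correction has size $O(s^2)$, and freezing its dependence on $y$ changes it by $O(s^3)$. The background differs from the product by $O(s)$. Therefore
\[
\Ric(g)=E+\Ric'(\psi h)+O(r)=(1-\psi)E+\psi E^-+[\Ric',\psi]h+O(\rho^{1/2})\, .
\]
The first and third terms on the right are supported where $r_N\ge\rho^{-1/4}$. The first is thus $O(\rho^{3/4})$. The third is bounded by
\[
C|\log\rho|^{-1}\big(r_N^{-2}|h|+r_N^{-1}|\nabla h|\big)\, .
\]
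This is $O(\rho^{1/2})$ if $h\in\cS_0$, and $O(|\log\rho|^{-1})$ if $h\in\cS_2$. \qed

\section{The Model over a Critical Ball}\label{s:critical}

After an orthogonal change of the coordinates $y$, the function on a rescaled critical ball is $f=\rho^Dw$ with $w=y_1+iy_2$.

\begin{proposition}\label{p:critical}
For $f=\rho^Dw$ there is a $\Gamma$-invariant Ricci flat metric $g\ge dy^2$ on $Z_f$. It is uniformly equivalent to $dy^2+\hat g$ outside a \emph{core} about the origin of diameter at most $C\rho$. For each $\epsilon>0$ and all small $\rho$, on $\{|w|\le1,\ r\le2\}$ we have
\[
\|g-\bar g\|\le C_\epsilon\rho^{1/2}\ \text{ where }|w|\ge\epsilon\, ,\qquad \|g-\go\|\le C_\epsilon\rho^{1/2}\ \text{ where }r\ge\epsilon\, .
\]
\end{proposition}

We first take $\rho=1$ and work over the whole plane. Then $Z_f=\dC^{m+1}$ and $w=P(z)$. Put
\[
R^2=|w|^2+r^2\, ,\qquad \varrho=|w|^{1/D}\, ,\qquad \mu=4-\frac4D-\frac16\in(2,4)\, .
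\]
We have $\varrho\le Cr$, so $r\ge cR^{1/D}$ for large $R$. The form $dV=(m+1)\,\omega[|w|^2]\wedge\nu_w$ is a constant multiple of the Euclidean volume form. Where $w\neq0$ we write $z=\delta_\ell\xi$ with $e^{D\ell}=w$ and $\xi\in N$.

\subsection{The Approximate Solution}

In the coordinates $(w,\xi)$ we have $\Phi=\varrho^2\phi$. Taking a Schur complement gives
\begin{equation}\label{e:semi}
\omega[|w|^2+\Phi]^{m+1}=\big(1+\varrho^2|w|^{-2}c(\xi)\big)\,dV\, ,\qquad c=D^{-2}\big(\phi-\tfrac14|\nabla\phi|^2\big)\, .
\end{equation}
We have $c=O(r^{-2})$ on $N$. In case (A) this follows from \eqref{e:phi}. In case (Q), \eqref{e:phi} gives $c=O(r^{-1})$, and the Bochner formula gives $\Delta c=-\frac12D^{-2}|o|^2=O(r^{-6})$, which implies the claim.

The Laplacian of $N$ maps functions of order $r^{1/6}$ onto functions of order $r^{1/6-2}$, see \cite[Section 2.2]{CH}. So we can solve $\frac14\Delta v=-c$ with $v=O(r^{1/6})$, and we may take $v$ invariant under $\Gamma$ and $\delta_{2\pi i/D}$. For large $R$ define
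\[
\Psi=|w|^2+r^2+\chi\Big(\frac r{|w|}\Big)\big(\Phi-r^2+V\big)\, ,\qquad V=\varrho^4|w|^{-2}v(\xi)\, .
\]

\begin{lemma}\label{l:approx}
For large $R$, $g[\Psi]$ is a metric with bounded geometry at scale $r$, uniformly equivalent to $dy^2+\hat g$, and
\[
\omega[\Psi]^{m+1}=\big(1+O(R^{-\mu})\big)\,dV\, .
\]
As $R\to\infty$, the ratios $\Psi/R^2$ and $|\nabla\Psi|^2/4\Psi$ tend to $1$, and so does the operator norm of $dw$.
\end{lemma}

\begin{proof}
First suppose $\theta=r/|w|\le1$. Put $a=\varrho^4|w|^{-2}r^{-2}(r/\varrho)^{1/6}$. Then
\begin{equation}\label{e:a}
a\le C\theta^2\, ,\qquad a\le CR^{2-\mu}r^{-2}\, ,\qquad \varrho^2|w|^{-2}c=O(a)\, .
\end{equation}
Use a unitary frame of $|dw|^2+\varrho^2g_N$. The fiber, mixed and base entries of $\omega[|w|^2+\Phi]$ are the identity, $O(\theta)$ and $1+O(\theta^2)$. By \eqref{e:semi} this matrix is uniformly positive. The corresponding entries of $\omega[V]$ are $O(a)$, $O(a\theta)$ and $O(a\theta^2)$, and its fiber block has trace $-\varrho^2|w|^{-2}c$. Adding $\omega[V]$ therefore multiplies the determinant by
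\[
1-\varrho^2|w|^{-2}c+O(a\theta^2+a^2)\, .
\]
By \eqref{e:semi} and \eqref{e:a}, the volume ratio is $1+O(a\theta^2)=1+O(R^{-\mu})$.

Next suppose $r\ge\epsilon|w|$ for a fixed $\epsilon>0$. Rescaling by $R$ turns the equation of $Z_f$ into $P(z)=R^{1-D}w$. Hence $g[|w|^2+r^2]=\go+O(R^{1-D})$. Moreover
\[
\omega[|w|^2+r^2]^{m+1}=e^{\cF}dV+\omega[r^2]^{m+1}=\big(1+O(R^{-4})\big)\,dV\, .
\]
Here we used \eqref{e:F}, and that $\omega[r^2]^{m+1}/dV$ is homogeneous of degree $2-2D$. The cutoff term in $\Psi$ is supported where $r\le2|w|$, and it is $O(R^{2-\mu})$ by \eqref{e:phi}. This proves the volume estimate, and also
\begin{equation}\label{e:cone}
g[\Psi]=\go+O(R^{-2})\qquad\text{where }r\ge\epsilon|w|\, .
\end{equation}

The limits as $R\to\infty$ follow from \eqref{e:cone} where $r\ge\epsilon|w|$. Where $r\le\epsilon|w|$ they hold up to an error $O(\epsilon)$, since there the metric is within $O(\epsilon)$ of $|dw|^2+\varrho^2g_N$, and $\Psi-|w|^2=O(r^2)$.
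\end{proof}

\subsection{Solving the Monge--Amp\`ere Equation}

Extend $\Psi$ to a $\Gamma$-invariant strictly plurisubharmonic function on $\dC^{m+1}$. Write $\omega=\omega[\Psi]$ and $dV=e^{F}\omega^{m+1}$. By Lemma \ref{l:approx}, after adding a constant to $\Psi$ we have everywhere
\[
\Psi\ge1\, ,\qquad Q:=\frac{|\nabla\Psi|^2}{4\Psi}\le\frac32\, ,\qquad |F|\le C\Psi^{-\tau}\, ,\quad\text{where }\tau=\frac\mu2\in(1,2)\, .
\]
Note that $\tau Q\le\frac32\tau<3\le m+1$. For a large constant $B$ define
\[
u_+=B\Psi^{1-\tau}\, ,\qquad u_-=-\int_\Psi^\infty\Big((1+Bs^{-\tau})^{\frac1{m+1}}-1\Big)ds\, .
\]
Then $u_-<0<u_+$, both are $O(R^{2-\mu})$, and
\begin{align*}
\tr_\omega\,\omega[u_+]&=-B(\tau-1)\Psi^{-\tau}(m+1-\tau Q)\le F\, ,\\
\frac{(\omega+\omega[u_-])^{m+1}}{\omega^{m+1}}&=1+B\Psi^{-\tau}\Big(1-\frac{\tau Q}{m+1}\Big)\ge e^F\, .
\end{align*}
The form $\omega+\omega[u_-]$ is positive, since its determinant is positive and $m$ of its eigenvalues equal $(1+B\Psi^{-\tau})^{1/(m+1)}$.

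The metric $\omega$ is complete with bounded geometry, and $F$ is bounded with all derivatives. By Cheng and Yau \cite[Theorem 4.4]{CY}, for each $\epsilon\in(0,1)$ the equation
\[
(\omega+\omega[u_\epsilon])^{m+1}=e^{F+\epsilon u_\epsilon}\omega^{m+1}
\]
has a solution which is bounded with all derivatives, and for which $\omega+\omega[u_\epsilon]$ is uniformly equivalent to $\omega$.

We claim that $u_-\le u_\epsilon\le u_+$. If $\sup(u_\epsilon-u_+)>0$, then $u_\epsilon$ has a positive lower bound along an Omori--Yau maximizing sequence. Along that sequence $F+\epsilon u_\epsilon\le\tr_\omega\omega[u_\epsilon]$, and the right side is at most $F$ plus an error tending to zero. This is a contradiction. If $\inf(u_\epsilon-u_-)<0$, then along a minimizing sequence $u_\epsilon$ has a negative upper bound, while $e^{F+\epsilon u_\epsilon}\ge e^F$ up to an error tending to zero. This is again a contradiction.

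Thus $u_\epsilon$ is bounded independently of $\epsilon$. Yau's second order estimate, which depends only on $\sup|u_\epsilon|$, $|F|_{C^2}$ and the curvature of $\omega$, makes the equivalence of the metrics uniform in $\epsilon$. By the Evans--Krylov and Schauder estimates, a subsequence converges to a solution of
\[
\omega[\Psi+u]^{m+1}=dV\, ,\qquad |u|\le CR^{2-\mu}\, .
\]
This decaying solution is unique by the maximum principle, so it is $\Gamma$-invariant.

Now work on a ball of radius comparable to $r$, rescaled to unit size. There $r^{-2}u$ and its complex Hessian are bounded, so Evans--Krylov and Schauder bound all of its derivatives. We may then read the equation as a linear elliptic equation for $r^{-2}u$ with right side $e^F-1=O(R^{-\mu})$. The Schauder estimates give
\begin{equation}\label{e:u}
|\nabla^ju|\le C_jR^{2-\mu}r^{-j}\, .
\end{equation}

\subsection{Proof of Proposition \ref{p:critical}}

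The metric $g_*=g[\Psi+u]$ is Ricci flat. The function $|\nabla w|^2$ is subharmonic, so Lemma \ref{l:approx} and the maximum principle give $g_*\ge|dw|^2$. For large $R$, the estimates \eqref{e:phi}, \eqref{e:a}, \eqref{e:cone} and \eqref{e:u} give
\begin{align*}
\|g_*-\bar g\|&\le C_\epsilon R^{2-\mu}r^{-3}\le C_\epsilon R^{-2+\frac1D+\frac16}\le C_\epsilon R^{-3/2}&&\text{where }|w|\ge\epsilon r\, ,\\
\|g_*-\go\|&\le C_\epsilon R^{-3}&&\text{where }r\ge\epsilon|w|\, .
\end{align*}

For general $\rho$ put $\lambda=\rho^{D/(D-1)}\le\rho$. The map $(w,z)\mapsto(\lambda w,\delta_{\log\lambda}z)$ takes $\{P=w\}$ to $\{P=\rho^Dw\}$, and it scales $\bar g$, $\go$ and $dy^2+\hat g$ by $\lambda^2$. Let $g$ be the image of $\lambda^2g_*$, and let the core be the image of a large fixed set $\{R\le R_0\}$. The regions in the statement correspond to $R\ge\epsilon/\lambda$, and the norm $\|\cdot\|$ is multiplied by $\lambda^{-1}$. Both differences are therefore at most $C_\epsilon\lambda^{1/2}\le C_\epsilon\rho^{1/2}$. \qed

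\section{Completing the Proof of Theorem \ref{t:glue}}\label{s:glue}

\subsection{Patching}

The norm $\|\cdot\|$ was chosen for the following lemma.

\begin{lemma}\label{l:patch}
Let $g_1,\dots,g_l$ have bounded geometry at scale $r\le C$, with $\|g_i-g_1\|\le\epsilon$ small. Let $\chi_i\ge0$ satisfy $\sum\chi_i=1$ and $|\nabla\chi_i|+r|\nabla^2\chi_i|\le C$. Then
\[
\Big|\Ric\Big(\sum\chi_ig_i\Big)-\sum\chi_i\Ric(g_i)\Big|\le C'\epsilon\, .
\]
\end{lemma}

\begin{proof}
Rescale by the value of $r$ at the given point. Then $h_i=g_i-g_1$ has $C^2$ norm at most $C\epsilon r$, and the first two derivatives of $\chi_i$ are at most $Cr$. Expand both sides about $g_1$. The linear terms differ by the commutators of $\chi_i$ with the linearized Ricci operator, applied to $h_i$, and these are at most $C\epsilon r^2$. The quadratic terms are at most $C\epsilon^2r^2$. Scaling back divides by $r^2$.
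\end{proof}

Let $g_\alpha$ be the metric over $B_\alpha$ given by Proposition \ref{p:regular} or \ref{p:critical}, scaled back by $s_\alpha$. Choose a partition of unity $\theta_\alpha$ subordinate to the balls, with $|\nabla^j\theta_\alpha|\le Cs_\alpha^{-j}$. On the tube define
\[
g_f=\sum_\alpha\chi_\alpha g_\alpha+\Big(1-\sum_\alpha\chi_\alpha\Big)\go\, ,\qquad \chi_\alpha=\theta_\alpha(y)\,\chi(r/s_\alpha)\, .
\]
Conclusion (1) of Theorem \ref{t:glue} is immediate.

To prove (2), fix a point and rescale so that the balls containing its projection have radii comparable to one. If $\go$ and some $g_\alpha$ both occur in the sum near this point, then $r\ge s_\alpha/A$, and so $\|g_\alpha-\go\|\le C\rho_\alpha^{1/2}$. If $g_\alpha$ and $g_{\alpha'}$ both occur, then one of the two balls is regular by (a3). Comparing the sizes of $|f|$ shows that the point lies a definite distance from the center of any critical ball. Hence both metrics are within $C\rho_\alpha^{1/2}$ of $\bar g$. The cutoffs satisfy the hypothesis of Lemma \ref{l:patch}, because $|\nabla y|+r|\nabla^2y|\le C$. That lemma and the Ricci bounds for the models give (2).

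\subsection{Distance Estimates}

The lower bounds in Propositions \ref{p:regular} and \ref{p:critical} give
\begin{equation}\label{e:lip}
g_f\ge\big(1-C\max_\alpha\rho_\alpha^{1/2}\big)\,dy^2\, ,
\end{equation}
which proves the first claim of (3). Outside the cores, $g_f$ is uniformly equivalent to $dy^2+\hat g$ on the tube. For $\hat g$ each fiber is either the cone or a rescaled copy of one fixed asymptotically conical manifold. So a point of $Q_s(y_0)$ can be joined to $\{r=s\}$ within its fiber by a path of $\hat g$-length at most $Cs$. A fiber meets at most one core, which costs at most $C\rho_\alpha s_\alpha\le s$ to cross. The set $Q_s(y_0)\cap\{r=s\}$ is uniformly bi-Lipschitz to the product of $B_s(y_0)$ with the link of radius $s$. This proves (3).

For (4), note that $g_{tf}$ converges to the product metric on compact subsets of $\{r>0\}$, and that $\{r\ge s\}$ is $Cs$-dense for small $t$ by (3). Curves in $T\times Y$ can be pushed off the singular set, so distances in $M_{tf}$ are asymptotically at most those in $T\times Y$.

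For the reverse inequality fix $\epsilon>0$. For small $s$ there is a radial $(1+\epsilon)$-Lipschitz map $Y\to Y$ which collapses $\{r\le s\}$ to the vertex and moves points by at most $\epsilon$. It induces a map $M_{tf}\to T\times Y$. For small $t$ this map is $(1+2\epsilon)$-Lipschitz, by \eqref{e:lip} on $\{r\le s\}$ and by the convergence of the metrics elsewhere. This proves (4) and completes the proof of Theorem \ref{t:glue}. \qed

\section{Proof of Theorem \ref{t:b2}}

By taking products with flat tori we may assume $n=6$. We use case (A).

\subsection{The Four Dimensional Factor}

Embed $\dZ[\zeta_{12}]$ as a lattice in $\dC^2$ by $\zeta_{12}\mapsto(\zeta_{12},\zeta_{12}^7)$. The group $\frac1{12}(1,7)$ acts on the quotient torus with isolated fixed points. Let $Y_0$ be the resulting flat orbifold.

\begin{lemma}\label{l:Y}
For each $\epsilon>0$ there is a compact orbifold $Y$ with $|\Ric|<\epsilon$ and $d_{GH}(Y,Y_0)<\epsilon$, which has exactly one singular point and is isometric near that point to a neighborhood of the vertex of $\dC^2/\frac19(1,2)$. It agrees with $Y_0$ outside the $\epsilon$-neighborhood of the singular points of $Y_0$.
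\end{lemma}

\begin{proof}
The elements of orders $6$ and $12$ fix only the origin of the torus, since $1-\zeta_6$ and $1-\zeta_{12}$ are units. So the other singular points have isotropy of order $q\in\{2,3,4\}$. A cyclic group of such an order acting freely on $S^3$ is conjugate in $O(4)$ to $\frac1q(1,-1)$. We resolve these points by Lemma \ref{l:isolated}, using the Gibbons--Hawking ALE manifolds \cite{GH}.

The cone at the origin is the quotient of $\dC^2/\frac14(1,-1)=\{z_1z_2=z_3^4\}$ by $\frac13(1,1,2)$, where $(z_1,z_2,z_3)=(u^4,v^4,uv)$. Blow up the ideal $(z_1,z_3)$. The result carries the Gibbons--Hawking orbifold metric with two centers of multiplicities $3$ and $1$. This metric is Ricci flat, ALE and toric, so it is invariant under our group of order three.

In one chart of the blow-up, the coordinates $(z_1/z_3,z_2,z_3)$ satisfy the equation of $\cC$ and have weights $(2,1,2)$. The quotient of this chart is $\cC/\Gamma$. The other chart is $\dC^2$, with coordinates $(z_1,z_3/z_1)$ of weights $(1,1)$. The quotient of the blow-up is therefore a Ricci flat ALE orbifold asymptotic to $\dC^2/\frac1{12}(1,7)$, with two singular points, of types $\frac19(1,2)$ and $\frac13(1,1)$. Using Lemma \ref{l:isolated} we glue it in, resolve the second point as before, and flatten the metric near the first.
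\end{proof}

\subsection{A Function with Many Zeros}

Fix a modulus for the Jacobi function ${\rm sn}$, and let $T$ be the quotient of $\dC$ by its period lattice. On $T$ this function has two simple zeros and two simple poles, and it is odd about each of these points.

\begin{lemma}\label{l:f}
For each $j\ge1$ and $\epsilon>0$ there is a function $f:T\to\dC$ with $4j^2$ zeros and $\cD(f)<\epsilon$ which has an $A$-admissible covering for some $A$.
\end{lemma}

\begin{proof}
Let $\varphi(w)={\rm sn}(jw)$ and $f_0=a(|\varphi|)\,\varphi$. Here $a$ is smooth and positive, with $a(x)=1$ for $x\le\frac12$ and $a(x)=x^{-2}$ for $x\ge2$. Then $f_0$ is smooth, and it vanishes exactly at the $4j^2$ zeros and poles of $\varphi$. Its argument is that of $\varphi$, and its modulus is a function of $|\varphi|$. The Cauchy--Riemann equations give $\cD(f_0)=0$.

Translate a zero to $w=0$. Nearby, $f_0$ or $\bar f_0$ is an odd holomorphic function, and so equals $cwe^{q}$ with $q$ holomorphic and $q=O(|w|^2)$. Replace $q$ by $\chi_sq$ at each zero, and call the result $f$. For $\ell=\sigma+i\vartheta=\frac16\log(cwe^{\chi_sq})$, estimate \eqref{e:log} gives
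\[
|\ell_w|\le C|w|^{-1}\, ,\qquad |\ell_{\bar w}|\le C|w|\,|\log s|^{-1}\, ,\qquad |\ell_{w\bar w}|\le C|\log s|^{-1}\, .
\]
Since $\Delta\vartheta=4\,{\rm Im}\,\ell_{w\bar w}$ and $\langle\nabla\sigma,\nabla\vartheta\rangle=2\,{\rm Im}(\ell_w\ell_{\bar w})$, we get $\cD(f)<\epsilon$ for small $s$.

Near each zero $f$ is now a multiple of a linear isometry. Take small critical balls about the zeros, and cover the complement of their half balls by finitely many regular balls.
\end{proof}

\subsection{Conclusion}

Given $j$, choose $Y$ from Lemma \ref{l:Y} with $\epsilon=1/j$, and choose $f$ from Lemma \ref{l:f} with $C_0\cD(f)<1/(2j)$. By Theorem \ref{t:glue}, for small $t$ the orbifold $M_{tf}$ satisfies $|\Ric|<1/j$ and lies within $2/j$ of $X=T\times Y_0$.

This orbifold has $4j^2$ singular points, each with tangent cone $\dC^3/\frac13(1,-1,1)$. Conjugating the second coordinate is an isometry from this cone to $\dC^3/\frac13(1,1,1)$. The latter is the asymptotic cone of Calabi's Ricci flat metric on $\mathcal O_{\mathbb{CP}^2}(-3)$, see \cite{Ca}. Lemma \ref{l:isolated} now gives a smooth manifold $M_j$ with $|\Ric|<1/j$ and $d_{GH}(M_j,X)<3/j$. For large $j$ it contains a fixed open subset of $X$, so the volumes are bounded from below.

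The manifold $M_j$ contains $4j^2$ disjoint copies of $\mathbb{CP}^2$. The Thom class of each has degree $-3$ on a line in that copy, and degree zero on the lines in the others. These classes are therefore independent, and $b_2(M_j)\ge4j^2$. \qed

\section{Proof of Theorem \ref{t:five}}

\subsection{The Metrics}

Let $X$ be the quotient of the unit sphere in $\dC\times\dC^2$ by $\frac19(0,1,2)$. Near its singular circle $T=\dR/2\pi\dZ$, it is a subset of $T\times\cC/\Gamma$, in case (A), with the metric
\[
g_S=\cos^2r\,dy^2+dr^2+\sin^2r\,g_{S^3}=dy^2+g_\cC+q\, .
\]
The tensor $q$ is $O(4)$-invariant and independent of $y$. We have $q=q_2+O(r^4)$, where $q_2$ has quadratic coefficients. Evaluating $\Ric(g_S)=4g_S$ at $r=0$ gives $\Ric'(q_2)=4(dy^2+g_\cC)$ on the flat product.

Let $f=te^{ijy}$, so that $\cD(f)=0$. Let $M_j$ be obtained from $X$ by inserting the tube of $f$. We repeat the proof of Theorem \ref{t:glue} with the following change. Let $\zeta=1-\chi(r_N/R_1)$, where $r_N=r|f|^{-1/6}$ and $R_1$ is large enough that $p$ is defined on the support of $\zeta$. Replace $\go$ by $g_S$, and replace $\bar g$ by $\bar g+\zeta q$. Here $g_S$ and $q$ are pulled back by $(y,p(z))$.

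In the notation of Section \ref{s:regular}, $\zeta q=\rho^2e^{2\sigma}\zeta q_2+O(r^3)$ with $\zeta q_2\in\cS_2$. So where $r_N\le\rho^{-1/2}$, the computation in the proof of Proposition \ref{p:regular} gives
\[
\Ric(\bar g+\zeta q)-4(\bar g+\zeta q)=E+E_S+O(r)\, ,\qquad E_S=\Ric'(\zeta q_2)-4(dy^2+g_N)\, .
\]
The tensor $E_S$ lies in $\cS_{-4}$, is $\kappa$-invariant, and satisfies $\beta(E_S)=0$. We may therefore correct $E+E_S$ by Proposition \ref{p:linear}, exactly as we corrected $E$. Where $r_N\ge\rho^{-1/2}$, the metric differs from $g_S$ by $\bar g-\go=O(r_N^{-3})$, as before.

The local models thus satisfy $|\Ric-4g|\le C_j|\log t|^{-1}$, and by Lemma \ref{l:patch} so does the patched metric. The distance estimates of Section \ref{s:glue} also apply, since $\zeta q=O(r^2)$. Taking $t$ small in terms of $j$, we obtain $|\Ric-4g|\le1/j$ and $d_{GH}(M_j,X)\le1/j$. The metric equals $g_S$ on a fixed open set, so there is no collapse.

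\subsection{The Topology}

Take $j\equiv1\pmod 6$ with $j>1$. Omitting the quotient by $\Gamma$ gives a triple cover $\tilde M_j$. It is the union of $\{|w|=1,\ r\le r_0,\ P(z)=tw^j\}$ and $D^2\times S^3/\dZ_3$. The map $(w,p(z))$ identifies $\{|w|\le1,\ r=r_0,\ P(z)=tw^j\}$ with the second piece, compatibly with the gluing. By weighted homogeneity, $\tilde M_j$ is therefore equivariantly the link of
\[
z_1z_2-z_3^3-w^j=0\, .
\]
This is the Brieskorn manifold $\Sigma(2,2,3,j)$, which is a homotopy sphere because $2$, $3$ and $j$ are pairwise coprime \cite{Br}. So $M_j$ is a homotopy lens space with fundamental group $\dZ_3$. Its $k$-invariant is a unit of $\dZ_3$, hence is $\pm1$, and so $M_j$ is homotopy equivalent to $S^5/\dZ_3$, see \cite[\S14E]{Wa}.

We distinguish the $M_j$ by the Atiyah--Singer invariant \cite[\S7]{AS}. Let $\gamma$ generate $\Gamma$. Suppose the action extends to a compact oriented $W^6$ with boundary $\tilde M_j$ and with isolated fixed points $x$, at which $\gamma$ has complex eigenvalues $\lambda_i(x)$. The invariant is
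\[
\alpha(M_j)=\sum_x\prod_{i=1}^3\frac{\lambda_i(x)+1}{\lambda_i(x)-1}-{\rm Sign}(\gamma,W)\, .
\]
Here ${\rm Sign}(\gamma,W)$ is the difference of the traces of $\gamma$ on the positive and negative parts of the Hermitian intersection form on $H_3(W;\dC)$. The number $|\alpha(M_j)|$ depends only on the homeomorphism type of $M_j$, see \cite[\S14B]{Wa}.

Take for $W$ the Milnor fiber, a large compact part of $\{z_1z_2-z_3^3-w^j=1\}$. There are $j$ fixed points, given by $z=0$. Each contributes a term of modulus $\cot^3(\pi/3)=3^{-3/2}$.

On homology $\gamma$ acts in the same way as $z_3\mapsto\zeta_3z_3$, since its action on $(z_1,z_2)$ lies in a circle action. By the computation of Pham and Brieskorn \cite{Br}, see also \cite{St}, the space $H_3(W;\dC)$ is an orthogonal sum of lines indexed by $1\le a\le2$ and $1\le b\le j-1$. On the line $(a,b)$ the element $\gamma$ acts by $\zeta_3^a$, and the form has the sign of $\sin\pi(\frac a3+\frac bj)$, up to one overall sign. For $a=1$ these signs sum to
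\[
q_j=2\lfloor2j/3\rfloor-(j-1)=(j-1)/3\, ,
\]
and for $a=2$ they sum to $-q_j$. Hence $|{\rm Sign}(\gamma,W)|=\sqrt3\,q_j$, and
\[
|\alpha(M_j)|\ge\frac{j-1}{\sqrt3}-\frac j{3\sqrt3}\longrightarrow\infty\, .
\]
A subsequence of the $M_j$ is therefore pairwise nonhomeomorphic. \qed

\section{Proofs of Theorems \ref{t:infinite} and \ref{t:cantor}}

We use case (Q). Let $Y$ be obtained by capping off $\cC\cap\{r\le1\}$ with the unit disc bundle of $T^*S^3$, and extending the metric smoothly in any way. Its Ricci curvature is bounded.

\subsection{The Functions}

Let $K\subset T$ be closed and nonempty. Let $\mathsf d$ be a regularized distance to $K$ as in \cite[Chapter VI]{Ste}. Thus $\mathsf d$ is comparable to ${\rm dist}(\cdot,K)$, is smooth off $K$, and satisfies $|\nabla^j\mathsf d|\le C_j\mathsf d^{1-j}$. Put
\[
\mathsf d_i=\mathsf d+\chi(2^i\mathsf d)\,(2^{-i}-\mathsf d)\, .
\]
This is smooth on $T$, is comparable to $\max\{\mathsf d,2^{-i}\}$, and satisfies $|\nabla^j\mathsf d_i|\le C_j\mathsf d_i^{1-j}$.

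For Theorem \ref{t:cantor} we take $f=t\,\mathsf d^{15}$ and $f_i=t\,\mathsf d_i^{15}$.

For Theorem \ref{t:infinite}, let $T$ be a large square two-torus with local coordinate $w$, and let $K=\{0\}$. We may choose $\mathsf d$ to equal $2^{-j}$ on the disc $|2^jw-1|\le\frac1{10}$ for every $j\ge1$. Let $G=a+i\,\chi(|w|/2)\,{\rm Im}\,w$ on $\dC$. Here $a$ is a smooth real function which equals $1$ for $|w|\ge2$, equals $|{\rm Re}\,w|-1$ near $w=\pm1$, and has the sign of $|w|-1$ on the real axis. Then $G$ is real on the real axis, equals $1$ for $|w|\ge4$, and vanishes only at $\pm1$. Near these points it equals $w-1$ and $-(\bar w+1)$. We take
\[
f=t\,\mathsf d^{15}\prod_{j\ge1}G\big(100(2^jw-1)\big)\, ,\qquad f_i=t\,\mathsf d_i^{15}\prod_{j=1}^{i-2}G\big(100(2^jw-1)\big)\, .
\]
At each point at most one factor differs from $1$.

In both situations $f_i=f$ outside a $C2^{-i}$-neighborhood of $K$. Take a Whitney covering whose radii are small fixed multiples of $\mathsf d_i$. In the second situation include a critical ball at each zero, and use rescaled copies of one covering on the discs where the factors differ from $1$. This covering is $A$-admissible for $f_i$, with $A$ independent of $i$ and $t$, and $\rho_\alpha$ is comparable to $t^{1/3}s_\alpha^4$.

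Fix $t$ small. By Theorem \ref{t:glue}, on the tube of $M_{f_i}$ we have
\[
|\Ric|\le Cs_\alpha^{-2}\rho_\alpha^{1/2}\le Ct^{1/6}\, .
\]
The metric outside the tube does not depend on $i$, and the diameters are bounded by Theorem \ref{t:glue}(3). After one fixed rescaling, the manifolds $M_{f_i}$ satisfy \eqref{e:class}.

\subsection{Identifying the Limit}

The definition of $M_f$ makes sense for the continuous function $f$, and gives a compact topological space.

\begin{lemma}\label{l:limit}
A subsequence of the $M_{f_i}$ converges to a space $X$ homeomorphic to $M_f$. The singular set of $X$ is $K\times\{0\}$, and it is bi-Lipschitz to $K$.
\end{lemma}

\begin{proof}
Let $U=M_f\setminus(K\times\{0\})$. This is a smooth manifold, where near points over $K$ we use the chart $(y,p(z))$. Each compact subset of $U$ embeds in $M_{f_i}$ for large $i$, by the identity where $f_i=f$ and by this chart elsewhere.

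On such a subset the metrics $g_{f_i}$ are uniformly equivalent and have bounded curvature. Indeed, over a neighborhood of $K$ they equal $\go$ by Theorem \ref{t:glue}(1), and elsewhere the numbers $s_\alpha$ and $\rho_\alpha$ are bounded from below. After passing to a subsequence, the distance functions converge locally uniformly to a distance on $U$ which induces its topology. Let $X$ be the completion.

For small $s$ and large $i$, Theorem \ref{t:glue}(3) gives $\diam\,Q_s(y)\le Cs$ in $M_{f_i}$ for all $y\in K$. The complement of the union of these sets lies in a fixed compact subset of $U$, and each of them meets the compact set $\{r=s\}$. Hence $M_{f_i}\to X$.

The same diameter bound shows that the identity of $U$ extends to a continuous surjection $M_f\to X$, which is Lipschitz on $K\times\{0\}$ and takes that set to $X\setminus U$. Since the projections to $T$ are $2$-Lipschitz, this map is injective and is bi-Lipschitz on $K\times\{0\}$. By compactness it is a homeomorphism.

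The points of $U$ are regular, by the curvature bound. If $y_0\in K$, then on $\{|y-y_0|\le cr\}$ the limit metric is $dy^2+g_\cC$. This metric is scale invariant and not flat, so $(y_0,0)$ is singular.
\end{proof}

This proves Theorem \ref{t:cantor}.

\subsection{Proof of Theorem \ref{t:infinite}}

By Lemma \ref{l:limit}, the limit $X\cong M_f$ has the single singular point $x=(0,0)$. The zeros of $f$ other than $0$ are real numbers $x_1>x_2>\cdots$ tending to $0$. On the intervals $I_a=[x_{a+1},x_a]$ the function $f$ is real, with alternating signs. Let $V_a=\dR^4\subset\dC^4$ if $f\ge0$ on $I_a$, and let $V_a=i\dR^4$ otherwise. Then
\[
S_a=\{(w,z)\in I_a\times V_a:\ P(z)=f(w)\}
\]
is a smoothly embedded four-sphere in $X\setminus\{x\}$.

The spheres $S_a$ and $S_b$ are disjoint if $|a-b|\ge2$. The spheres $S_a$ and $S_{a+1}$ meet only at $(x_{a+1},0)$. In the chart $z$ at that point they are $\dR^4$ and $i\dR^4$, so the intersection is transverse.

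Consider a nonempty finite sum of distinct classes $[S_b]\in H_4(X;\dZ_2)$, and let $a$ be its largest index. The mod two Thom class of $S_{a+1}$ takes the value $1$ on this sum. The classes $[S_b]$ are therefore linearly independent. Every neighborhood of $x$ contains all but finitely many of the spheres, which proves the theorem. \qed

\end{document}
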